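\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathrsfs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{assumptions}{The Assumptions}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\gap}{\operatorname{gap}}

\begin{document}
\title{Ma\~n\'e's conjecture beyond the $C^2$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ma\~n\'e conjectured that, after adding a generic potential to a Tonelli Lagrangian on a closed manifold, the action is minimized by a single hyperbolic periodic orbit or fixed point. In this paper, we prove the conjecture in the $C^{2+\alpha}$ topology for $0<\alpha\le 1/20$, on every closed manifold. The exponent does not depend on the dimension or on the Lagrangian, and nothing is assumed about the Aubry set. The Euler--Lagrange vector field is thus perturbed by a $C^{1+\alpha}$-small amount. Our strategy builds on a method from ergodic optimization, used by Li and Zhang for expanding Thurston maps, which compares the action of a periodic orbit with its gap.
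\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Closing lemmas ask whether recurrence can be turned into periodicity by a small change of a dynamical system. The difficulty depends on the meaning of ``small''. C.~Pugh's lemma \cite{Pu67} holds in the $C^1$ topology, in which the size of a perturbation is unchanged by rescaling. In a stronger topology, a perturbation supported at a small scale loses a power of that scale.

R.~Ma\~n\'e proposed a variational version of this problem. Let $M$ be a closed connected smooth manifold of dimension $n\ge2$. A \emph{Tonelli Lagrangian} is a $C^\infty$ function $L\colon TM\to\R$ that is superlinear and has positive definite Hessian on each fiber. Following J.~Mather \cite{Mat91}, an invariant probability measure of the Euler--Lagrange flow is called \emph{minimizing} if it minimizes the integral of $L$. The supports of these measures lie in the \emph{Aubry set}, which lies in the \emph{Ma\~n\'e set}. Ma\~n\'e \cite{Ma96, Ma97} proved that $L+V$ has a unique minimizing measure for a generic potential $V\colon M\to\R$. He conjectured that this measure is generically supported on a hyperbolic periodic orbit or fixed point. The conjecture can be posed in each $C^r$ topology on potentials. Since the vector field depends on $\nabla V$, Pugh's setting corresponds to $r=2$.

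A.~Figalli and L.~Rifford \cite{FR15a, FR15b} closed Aubry sets by $C^1$-small potentials, and by $C^2$-small potentials when there is a sufficiently smooth critical subsolution. G.~Contreras, Figalli, and Rifford \cite{CFR15} showed that Aubry sets on surfaces are $C^2$-generically hyperbolic. The closest earlier work is that of Contreras \cite{Co24}, who closed hyperbolic Ma\~n\'e sets by $C^2$-small potentials and deduced the $C^2$ conjecture on surfaces.

There is a parallel theory, ergodic optimization, in which the dynamics is fixed and one maximizes the integral of a potential. Generic periodicity was conjectured there by G.~Yuan and B.~Hunt \cite{YH99}, and proved for uniformly hyperbolic systems in \cite{Co16, HLMXZ19}, building on \cite{BQ07, QS12}. Zhiqiang Li and Yiwei Zhang \cite{LZ25} extended it to expanding Thurston maps, which are not uniformly expanding. Their key step \cite[Lemma~8.1]{LZ25}, adapted from \cite{HLMXZ19}, produces a periodic orbit whose defect is small compared with its \emph{gap}, the distance of its closest self-approach. It rests on the fact that an orbit with a small gap can be cut into one of at most half the period. They then add a penalty for the distance to this orbit and use a sub-action to show that the orbit becomes optimal. The proof in \cite{Co24} follows the same scheme.

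In this paper, we use this scheme without assuming hyperbolicity and in a topology stronger than $C^2$. The main obstacle is a mismatch of exponents. A jump of size $\delta$ costs action $\delta^2$, whereas a $C^r$-small potential of width $\delta$ has height less than $\delta^r$.

\subsection{Main Results}
For $r\in(2,3]$, let $\|\cdot\|_r$ be the $C^r$ norm, and let $c^r(M)$ be the closure of $C^\infty(M)$ in this norm. For $r<3$ this is the little H\"older space. Let $\sH(L)$ be the set of $V\in C^2(M)$ for which the Ma\~n\'e set of $L+V$ is a single hyperbolic fixed point, or a single periodic orbit that is hyperbolic in its energy level. For such $V$, this orbit is also the Aubry set and supports the unique minimizing measure.

\begin{theorem}[{\bf Ma\~n\'e's conjecture in the $C^{2+\alpha}$ topology}]\label{t_main}
Let $L$ be a Tonelli Lagrangian on a closed manifold $M$, and let $2<r\le 2+\frac1{20}$. Then $\sH(L)\cap c^r(M)$ is open and dense in $c^r(M)$. In particular, $\sH(L)$ contains $C^\infty$ potentials of arbitrarily small $C^r$ norm.
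\end{theorem}

The next theorem gives, in the same topology, the version of the conjecture in which the cohomology class varies (see \cite{Ma96} and \cite[Conjecture~1.4]{Mas10}).

\begin{theorem}[{\bf Generic cohomology classes}]\label{t_coh}
Under the hypotheses of Theorem~\ref{t_main}, for each $V$ in a residual subset of $c^r(M)$, the classes of closed $1$-forms $\varpi$ with $V\in\sH(L-\varpi)$ form an open and dense subset of $H^1(M,\R)$.
\end{theorem}

The exponent $1/20$ has not been optimized, and we do not prove the conjecture in $C^3$. One part of the argument does reach $C^3$. Normalize $L$ so that minimizing measures have zero action, and let $a(T)$ be the least action of a closed curve with period in $[1,T]$.

\begin{theorem}[{\bf Closing slowly recurrent Aubry sets}]\label{t_slow}
Let $L$ be a Tonelli Lagrangian on $M$ and $r\in(2,3]$. If $T^{2/(r-2)}a(T)$ is unbounded, then $\sH(L)$ contains $C^\infty$ potentials of arbitrarily small $C^r$ norm.
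\end{theorem}

\subsection{Strategy and plan of the paper}
We suppose that no potential in some $C^r$ ball has a periodic minimizing measure. We then find loops of smaller and smaller action until the action is small enough, relative to the gap, to give a contradiction.

First we consider loops whose period is a large power of the inverse gap. A sub-action defined on the loop itself lets us cut a competing orbit only once in a long time, so that a weak penalty pays for each cut. Such loops can therefore be made minimizing. It follows that $a(T)=O(T^{-2/(r-2)})$ \emph{uniformly on the ball}.

A loop of very small action therefore has few strands. We enclose these strands in convex wells, and use the uniform bound again, in an iteration of De Giorgi type, to confine a minimizing measure to the wells. This makes the second variation coercive. Potentials with positive transverse Hessian were used for a similar purpose in \cite{CI99, CFR15}.

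Next we perturb so that all loops of small action have nearly the same distribution. Convexity of the optimal value in the potential is also exploited, for circle maps, in \cite{GSZ25}. An orbit segment without close returns is then determined by its endpoints. This is related to the observation of X.~Bressaud and A.~Quas \cite{BQ07} that, in the absence of short cycles, a word is determined by its set of letters. Counting endpoints gives $a(2T)\le a(T)^{9/8}$ for some large $T$. This power gain removes the mismatch of exponents.

Sections~\ref{s_not} and~\ref{s_pre} contain notation and preliminaries, and Section~\ref{s_ass} states the standing assumptions. The first step is carried out in Section~\ref{s_gap}, the second in Sections~\ref{s_conf} and~\ref{s_wells}, and the third in Section~\ref{s_count}. The main theorems are proved in Section~\ref{s_proofs}.

\section{Notation}\label{s_not}

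Fix a smooth Riemannian metric on $M$ with distance $d$. The closed $s$-neighborhood of a set $E$ is $N^s(E)$. We normalize $\|\cdot\|_r$ so that it dominates the $C^2$ norm. The letters $C$ and $c$ denote positive constants that may change from line to line.

For $V\in C^2(M)$, a \emph{$V$-orbit} is a solution $\zeta\colon\R\to M$ of the Euler--Lagrange equation of $L+V$. A \emph{closed curve} is an absolutely continuous map $\gamma\colon\R/T\Z\to M$, and $|\gamma|:=T$ is its period. It is a \emph{loop} if $|\gamma|\ge1$. We write $\int_\gamma\varphi:=\int_0^{T}\varphi(\gamma(t))\,dt$, and $\mu_\gamma$ for the probability measure equidistributed along $(\gamma,\dot\gamma)$. The \emph{gap} of $\gamma$ is
\[
\gap(\gamma):=\min\{d(\gamma(t),\gamma(t')) : t,t' \text{ are at distance at least $2$ in }\R/T\Z\}.
\]

Let $-c(V)$ be the infimum of $\int(L+V)\,d\mu_\gamma$ over all closed curves. For a curve $\gamma$, set
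\[
\A_V(\gamma):=\int\bigl(L(\gamma,\dot\gamma)+V(\gamma)+c(V)\bigr)\,dt .
\]
Thus $\A_V\ge0$ on closed curves, and $|c(V)-c(V')|\le\|V-V'\|_\infty$. Define the nonincreasing function
\[
a_V(T):=\inf\{\A_V(\gamma):\gamma\text{ is a loop},\ |\gamma|\le T\}.
\]
Finally, $\sP$ is the set of $V\in C^3(M)$ for which $L+V$ has a minimizing measure supported on a periodic orbit or a fixed point.

\section{Preliminaries}\label{s_pre}

We recall the facts we need from Aubry--Mather theory, and then prove some estimates for cutting and pasting orbits.

\subsection{Aubry--Mather theory}
The Ma\~n\'e set of $L+V$ consists of the velocity vectors of those $V$-orbits whose segments minimize $\A_V$ among curves of any duration with the same endpoints. For the Aubry set, one requires that each segment be a subarc of closed curves with arbitrarily small $\A_V$. A \emph{Mather orbit} of $V$ is a $V$-orbit in the support of a minimizing measure. A probability measure $\nu$ on $TM$ is \emph{closed} if $\int|v|\,d\nu<\infty$ and $\int df\,d\nu=0$ for all $f\in C^1(M)$.

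\begin{prop}\label{p_facts}
Let $V\in C^2(M)$.
\begin{enumerate}
\item[(i)] The functional $\int(L+V)\,d\nu$ on closed measures has weakly compact sublevel sets. Its minimum is $-c(V)$, and its minimizers are exactly the minimizing measures.
\item[(ii)] Mather orbits lie in the Aubry set. This set has energy $c(V)$ and is a Lipschitz graph over its projection to $M$.
\item[(iii)] Among loops of period at most $T$, the least action and the least mean action are attained by closed $V$-orbits. The same holds for loops of a given period.
\item[(iv)] Let $\mu$ be an ergodic minimizing measure, and let $\varphi\ge0$ be smooth and vanish exactly on the projection of its support. Then $c(V+\varphi)=c(V)$, and the Ma\~n\'e set of $L+V+\varphi$ is the support of $\mu$.
\item[(v)] Each $V\in\sP$ is a $C^3$ limit of potentials in $\sH(L)$. The condition $V\in\sH(L)$ persists under $C^2$-small changes of $V$ and under adding a small closed $1$-form to $L$.
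\item[(vi)] If $H$ is the Hamiltonian of $L+V$, there is $u\in C^{1,1}(M)$ with $H(x,du_x)\le c(V)$.
\end{enumerate}
\end{prop}

For (i)--(iii), see \cite{Mat91, Ma96, CDI97, FS04}. In (iv), the new Aubry set is the support of $\mu$ by (ii). It is a single static class, so it equals the Ma\~n\'e set \cite{Ma97, CP02}. The first part of (v) is proved in \cite{CI99} by adding a small multiple of the squared distance to the orbit. The second follows from the upper semicontinuity of the Ma\~n\'e set and the local maximality of hyperbolic orbits; see \cite{CI99, CP02} and \cite[Section~1]{Co24}. Statement (vi) is P.~Bernard's theorem \cite{Be07}.

By (iii), $a_V(T)>0$ for all $T$ if $V\in C^3(M)\setminus\sP$. With $u$ as in (vi), $X_V(x):=\partial_pH(x,du_x)$ is a Lipschitz vector field. The function $L+V+c(V)-du$ is nonnegative, and it is at least $c|v-X_V(x)|^2$ for bounded $v$. Hence, if $\zeta|_I$ has bounded speed and is a subarc of a closed curve $\Gamma$, then
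\begin{equation}\label{e_X}
\int_I|\dot\zeta-X_V(\zeta)|^2\,dt\le C_V\,\A_V(\Gamma).
\end{equation}
In particular, Mather orbits are integral curves of $X_V$. By Gronwall's inequality, on time intervals of bounded length, $\zeta|_I$ follows the flow of $X_V$ up to an error $O(\A_V(\Gamma)^{1/2})$.

\subsection{Cutting and pasting orbits}
In this subsection all potentials have $C^2$ norm at most $1$. All orbits are Mather orbits, or closed orbits whose mean action is below a fixed bound. By conservation of energy their speeds are uniformly bounded. The constants are uniform over these potentials and orbits.

\begin{lemma}\label{l_deform}
There is $\delta_0>0$ with the following property. Let $\zeta$ be a $V$-orbit and $\delta:=d(x,\zeta(t))\le\delta_0$. Then $\zeta$ can be moved by at most $C\delta$ on $(t-1,t+1)$ so that it passes through $x$ at time $t$ and $\A_V$ increases by at most $C\delta^2$.
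\end{lemma}

\begin{proof}
Extend $\exp_{\zeta(t)}^{-1}x$ by parallel transport along $\zeta$, multiply by a fixed bump function, and apply the exponential map. The first variation of the action vanishes, and the second is $O(\delta^2)$.
\end{proof}

\begin{lemma}[Splitting]\label{l_split}
Let $t'\ge t+2$ and $\delta:=d(\zeta(t),\zeta(t'))\le\delta_0$, where either
\begin{enumerate}
\item[(a)] $\zeta$ is a Mather orbit of $V$, and $A:=0$; or
\item[(b)] $\zeta$ is a closed $(V+W)$-orbit with $W\ge0$ and $|\zeta|\ge t'-t+2$, and $A:=\A_V(\zeta)+\int_\zeta W$.
\end{enumerate}
Then moving $\zeta|_{[t,t']}$ by at most $C\delta$ on $[t'-1,t']$ gives a loop with $\A_V\le A+C\delta^2$.
\end{lemma}

\begin{proof}
In case (b), deform $\zeta$ so that it passes through $\zeta(t)$ at time $t'$. The result splits into two closed curves whose actions $\A_V$ are nonnegative and have sum at most $A+C\delta^2$. In case (a), do the same with closed curves of arbitrarily small action that contain $\zeta|_{[t,t'+1]}$.
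\end{proof}

For large $T$, two of the points $\zeta(2j)$, $0\le 2j\le T$, on a Mather orbit are within $CT^{-1/n}$ of each other. Hence
\begin{equation}\label{e_rec}
a_V(T)\le CT^{-2/n}.
\end{equation}

\begin{lemma}[Splicing]\label{l_splice}
Let $\zeta$ be a Mather orbit of $V$ and $\gamma$ a loop. Suppose that $t_2\ge t_1+2$ and $\zeta(t_1),\zeta(t_2)\in N^\delta(\gamma)$, where $\delta\le\delta_0$. Then $\zeta|_{[t_1+1,t_2-1]}$ is a subarc of a loop $\Gamma$ with
\[
|\Gamma|\le t_2-t_1+|\gamma|\qquad\text{and}\qquad \A_V(\Gamma)\le\A_V(\gamma)+C\delta^2 .
\]
\end{lemma}

\begin{proof}
Take a closed curve of arbitrarily small action containing $\zeta|_{[t_1-1,t_2+1]}$, and deform it to meet $\gamma$ at the times $t_1$ and $t_2$. These two points divide each of the two curves into two arcs. The four arcs recombine into two closed curves, each of nonnegative action. Let $\Gamma$ be the one containing the times $[t_1,t_2]$.
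\end{proof}

\begin{lemma}[Localization]\label{l_loc}
Let $\mathcal N\subseteq TM$ be a neighborhood of the Ma\~n\'e set of $L+V_0$. There is $\epsilon>0$ such that, if $\|V-V_0\|_{C^2}<\epsilon$, then $\mathcal N$ contains every Mather orbit of $V$, and every loop that is a $V$-orbit with $\A_V<\epsilon$.
\end{lemma}

\begin{proof}
Otherwise there are such orbits $\zeta_k$, with $\epsilon_k\to0$, whose initial vectors are outside $\mathcal N$. A subsequence converges to a $V_0$-orbit $\zeta$. A segment of $\zeta_k$ of duration $t$ is a subarc of a closed curve of action at most $(t+1)\epsilon_k$. It therefore minimizes the action between its endpoints up to this error. So $\zeta$ is in the Ma\~n\'e set, a contradiction.
\end{proof}

\section{The Assumptions}\label{s_ass}

The following hypotheses hold in Sections~\ref{s_ass}--\ref{s_count}. From Section~\ref{s_conf} on, we also take $r=2+\frac1{20}$, so that $\kappa=40$.

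\begin{assumptions}\quad
\begin{enumerate}
\item $r\in(2,3]$ and $\kappa:=2/(r-2)$.
\item $c(0)=0$, and the Ma\~n\'e set of $L$ is the support $\cK$ of an ergodic minimizing measure.
\item There is $\epsilon\in(0,1)$ such that no $V\in\sP$ satisfies $\|V\|_r<\epsilon$.
\end{enumerate}
\end{assumptions}

Write $X:=X_0$ and $c_0:=1/(10n)$. The set $\cK$ lies in the graph of $X$ and contains no periodic orbit. It contains no zero vector $(x,0)$, since then $L(x,0)=0$ and $a_0(1)=0$. So each orbit in $\cK$ is an injective immersion into $M$.

Fix a small neighborhood $\mathcal N$ of $\cK$, and decrease $\epsilon$ so that Lemma~\ref{l_loc} applies. A $V$-orbit is called \emph{regular} if $\|V\|_{C^2}<\epsilon$ and it stays in $\mathcal N$. If $\mathcal N$ and $\epsilon$ are small enough, then the following statements hold by compactness, with uniform constants.
\begin{enumerate}
\item[(R1)] Regular orbits have bounded derivatives up to order $3$. Along them, $|\dot\zeta|$ and $|X(\zeta)|$ are at least some $v_0>0$, and $d(\zeta(t),\zeta(t'))\ge c|t-t'|$ for $|t-t'|\le100$.
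\item[(R2)] Let $\zeta$ be regular. After decreasing $\delta_0$, each $x$ within $\delta_0$ of $\zeta(t_0)$ has a unique nearest point $\zeta(\sigma(x))$ on $\zeta([t_0-10,t_0+10])$. We call $\sigma(x)$ the \emph{phase} of $x$. It is bounded in $C^2$, so the squared distance to the arc is bounded in $C^3$.
\item[(R3)] Along another regular orbit, the time derivative of the phase is within $c_0/16$ of $1$.
\end{enumerate}
For (R3), note that both velocities are close to $X$.

Fix a smooth nondecreasing function $\psi$ with $\psi(x)=x$ on $[0,1]$ that is constant on $[4,\infty)$. Let $\Delta$ be small, and let $\gamma$ be a regular closed orbit with $\gap(\gamma)\ge10\Delta$. The \emph{$(\eta,\Delta)$-channel} of $\gamma$ is the potential $W:=\eta\Delta^2\psi\bigl(d(\cdot,\gamma)^2/\Delta^2\bigr)$. By (R2), $\|W\|_{C^k}\le C\eta\Delta^{2-k}$ for $k\le3$. Hence
\begin{equation}\label{e_channel}
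W|_\gamma=0,\qquad W\ge\eta\min\{d(\cdot,\gamma),\Delta\}^2,\qquad \|W\|_r\le C\eta\Delta^{2-r}.
\end{equation}

\section{A closing lemma for long loops}\label{s_gap}

The goal of this section is the following uniform bound.

\begin{prop}\label{p_poly}
There is $C_0$ such that $a_V(T)\le C_0T^{-\kappa}$ for all $T\ge1$ and all $V\in C^3(M)$ with $\|V\|_r<\epsilon/2$.
\end{prop}

A drop of $a_V$ produces a loop with a controlled gap. If this loop is long, it can be made minimizing, which the Assumptions forbid.

\begin{lemma}\label{l_drop}
There is $C_1$ with the following property. Let $V$ be as in Proposition~\ref{p_poly}, $T\ge C_1$, and $B:=a_V(T)$. If $TB^{1/\kappa}\ge C_1$, then $a_V(3T/2)>(1-c_0)B$.
\end{lemma}

\begin{proof}
Suppose not. Let $\gamma_0$ attain $a_V(3T/2)\le(1-c_0)B$. Its period $T_0$ lies in $(T,3T/2]$. Set $T_2:=(1+c_0/2)T_0\le2T$ and $S:=c_0T_0/4$. By (\ref{e_rec}), $B$ is small when $C_1$ is large.

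\smallskip
\emph{Step 1: the gap.} Let $W\ge0$ with $\|W\|_r<\epsilon/2$, and let a loop $\gamma$ be a $(V+W)$-orbit with
\begin{equation}\label{e_cheap}
|\gamma|\le2T\qquad\text{and}\qquad\A_V(\gamma)+\int_\gamma W\le(1-c_0/2)B.
\end{equation}
Then $\A_{V+W}(\gamma)\le B$, so $\gamma$ is regular. At a self-approach of size $\delta$, the shorter of the two arcs has duration at most $T$. Lemma~\ref{l_split} gives $B\le(1-c_0/2)B+C\delta^2$. Thus $\gap(\gamma)\ge10\Delta$, where $\Delta:=c\sqrt B$. This applies to $\gamma_0$ with $W=0$.

Set $\eta:=c'\Delta^{r-2}$, with a constant $c'$ so small that $(\eta,\Delta)$-channels have $C^r$ norm less than $\epsilon/4$. Then $\eta T\ge cC_1$ is as large as we wish.

\smallskip
\emph{Step 2: a loop that is optimal among somewhat longer loops.} Let $W_0$ be the channel of $\gamma_0$. Let $\gamma_1$ minimize the mean of $L+V+W_0+c(V)$ among loops of period at most $T_2$. Denote its period by $T_1$ and this mean by $e$. Comparison with $\gamma_0$ gives $0\le e\le(1-c_0)B/T_0$. So $\gamma_1$ satisfies (\ref{e_cheap}) with $W=W_0$. We claim that
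\begin{equation}\label{e_room}
T_1+S\le T_2.
\end{equation}
Let $\Omega$ be the set of $t\in\R/T_1\Z$ with $d(\gamma_1(t),\gamma_0)<\Delta$. By (\ref{e_cheap}), its complement has measure at most $B/(\eta\Delta^2)\le C/\eta\le c_0T_0/16$. The phase $\sigma\colon\Omega\to\R/T_0\Z$ relative to $\gamma_0$ is injective. Indeed, if $\sigma(t)=\sigma(t')$, then $d(\gamma_1(t),\gamma_1(t'))<2\Delta$. The gap of $\gamma_1$ and (R1) give $|t-t'|\le C\Delta$, and then (R3) gives $t=t'$. Hence $(1-c_0/16)|\Omega|\le T_0$. So $T_1\le(1+c_0/4)T_0$, which is (\ref{e_room}).

\smallskip
\emph{Step 3: a sub-action on $\gamma_1$.} Let $L_1:=L+V+W_0+c(V)-e$. The function $U(\sigma):=\int_0^\sigma L_1(\gamma_1,\dot\gamma_1)\,dt$ is $T_1$-periodic. Every closed curve $\Gamma$ has $L_1$-action at least $-e|\Gamma|$, and loops of period at most $T_2$ have nonnegative $L_1$-action. Let $\xi$ be a curve from $\gamma_1(\sigma)$ to $\gamma_1(\sigma')$ of duration $t\ge1$. Closing it with an arc of $\gamma_1$ and using (\ref{e_room}), we get
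\begin{equation}\label{e_sub}
\int L_1(\xi,\dot\xi)\ge U(\sigma')-U(\sigma)-
\begin{cases}0&\text{if }t\le S,\\ e(t+T_1)&\text{if }t>S.\end{cases}
\end{equation}

\smallskip
\emph{Step 4: $\gamma_1$ becomes minimizing.} Let $W_1$ be the channel of $\gamma_1$. Suppose that some closed curve has negative $(L_1+W_1)$-action. Repeating it and minimizing with the period fixed, we get such a curve $\zeta$ that is a $(V+W_0+W_1)$-orbit with $|\zeta|\ge S$.

Divide its time circle into blocks of equal length $b\in[S/4,S/2]$. Let $d_i$ be the minimum of $d(\zeta(t),\gamma_1)$ over the times in the $i$-th block at distance at least $1$ from its ends. Call the block \emph{near} if $d_i\le\Delta$, and \emph{far} otherwise. In each near block, use Lemma~\ref{l_deform} to make $\zeta$ meet $\gamma_1$ at a time where $d_i$ is attained. This raises the $(L_1+W_1)$-action by at most $Cd_i^2$. Along the new curve, the integral of $W_1$ over the $i$-th block is at least $(b/2)\eta\min\{d_i,\Delta\}^2$.

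Apply (\ref{e_sub}) between consecutive meeting times. The terms in $U$ cancel. Nothing is lost between adjacent near blocks. Across $k\ge1$ far blocks, the loss is at most $e((k+2)b+T_1)\le CkB$. Therefore
\[
\int(L_1+W_1)(\zeta,\dot\zeta)\ge\sum_{\text{near}}\Bigl(\frac{b\eta}2-C\Bigr)d_i^2+\sum_{\text{far}}\Bigl(\frac{b\eta}2\Delta^2-CB\Bigr).
\]
If no block is near, the same bound follows from $\int L_1\ge-e|\zeta|$. Since $b\eta\ge c\eta T$ and $\Delta^2\ge cB$, the right side is nonnegative for large $C_1$. So no such curve exists.

As $\gamma_1$ has zero $(L_1+W_1)$-action, $V+W_0+W_1\in\sP$. This contradicts the Assumptions.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p_poly}]
Suppose that $Ta_V(T)^{1/\kappa}\ge C_1$ for some $T\ge C_1$. Since $\frac32(1-c_0)^{1/\kappa}\ge1$, Lemma~\ref{l_drop} shows that the same inequality holds at $3T/2$. By induction, $a_V((3/2)^jT)\ge(1-c_0)^ja_V(T)$ for all $j$. This contradicts (\ref{e_rec}), because $1-c_0>(3/2)^{-2/n}$. For $T\le C_1$, use (\ref{e_rec}).
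\end{proof}

\section{Confinement of a minimizing measure}\label{s_conf}

From now on $r=2+\frac1{20}$ and $\kappa=40$. In this section, we trap a minimizing measure near a given loop by a potential with very small Hessian. A single barrier would only make excursions rare, so we use a sequence of barriers.

\begin{lemma}\label{l_conf}
Let $s>0$ be sufficiently small, $W\in C^3(M)$ with $\|W\|_r<\epsilon/8$, and $\gamma$ a loop with $\A_W(\gamma)\le s^{4.2}$. Then there is $V'\in C^3(M)$ with $\|V'\|_{C^k}\le Cs^{3-k}$ for $0\le k\le3$ such that $L+W+V'$ has a minimizing measure supported over $N^s(\gamma)$.
\end{lemma}

\begin{proof}
For $j\ge0$, set
\[
\rho_j:=2^{-j-2}s,\qquad s_j:=(1-2^{-j})s,\qquad h_j:=2^{-j}\rho_j^3,\qquad e_j:=64^{-j}s^{4.2}.
\]
Then $s_{j+1}=s_j+2\rho_j$. Choose smooth $\Psi_j\colon M\to[0,1]$ that vanish on $N^{s_j}(\gamma)$, equal $1$ outside $N^{s_j+\rho_j}(\gamma)$, and satisfy $\|\Psi_j\|_{C^k}\le C\rho_j^{-k}$ for $k\le3$. Put $V_j:=W+\sum_{i<j}h_i\Psi_i$ and $V':=\sum_ih_i\Psi_i$. The bounds on $V'$ hold, and $\|V_j\|_r<\epsilon/2$ by interpolation.

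We construct loops $\gamma_j\subseteq N^{s_j}(\gamma)$ with $\A_{V_j}(\gamma_j)\le e_j$, starting from $\gamma_0:=\gamma$. Suppose that $\gamma_j$ is given. Since $\Psi_j$ vanishes on it, $0\le c(V_j)-c(V_{j+1})\le e_j$. By Proposition~\ref{p_poly}, there is a closed $V_{j+1}$-orbit $\gamma_{j+1}$ with $\A_{V_{j+1}}(\gamma_{j+1})\le e_{j+1}$ and $1\le|\gamma_{j+1}|\le Ce_j^{-1/40}$. As $\A_{V_j}(\gamma_{j+1})\ge0$, we get
\[
h_j\int_{\gamma_{j+1}}\Psi_j\le e_{j+1}+e_j|\gamma_{j+1}|\le Ce_j^{39/40}\le C\,32^{-j}s^{4.09}.
\]
If $\gamma_{j+1}$ left $N^{s_{j+1}}(\gamma)$, then, its speed being bounded, the left side would be at least $ch_j\rho_j\ge c\,32^{-j}s^4$. This is impossible for small $s$, and the construction is complete.

We have $\int(L+W+V')\,d\mu_{\gamma_j}\to-c(W+V')$. By Proposition~\ref{p_facts}~(i), any limit of these measures has the required properties.
\end{proof}

\section{Convex wells and the second variation}\label{s_wells}

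In this section, we find an open set of potentials for which Mather orbits that stay close for a long time become exponentially close.

\begin{prop}\label{p_exp}
There are $V_*\in C^3(M)$ with $\|V_*\|_r<\epsilon/4$ and constants $\epsilon_*,\lambda,C_*>0$ with the following property. Let $\|V-V_*\|_{C^2}<\epsilon_*$, let $\zeta,\xi$ be Mather orbits of $V$, and let $m\ge10$. Suppose that $\sigma\colon[-m,m]\to\R$ is continuous and $d(\xi(t),\zeta(\sigma(t)))\le\epsilon_*$ for all $t\in[-m,m]$. Then there are $t\in[-1,1]$ and $t'\in[\sigma(t)-1,\sigma(t)+1]$ with
\[
d(\xi(t),\zeta(t'))\le C_*e^{-\lambda m}.
\]
\end{prop}

The construction depends on a small parameter $s$, and until the last subsection the constants do not depend on $s$. Set
\begin{gather*}
T:=s^{-0.075},\quad N:=s^{-0.11},\quad \ell:=s^{0.51},\quad \eta:=s^{0.97},\quad h:=s^{2.18},\\
\omega:=\eta T^2s^2=s^{2.82},\qquad D:=\ell/(100T),\qquad P:=100Ts .
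\end{gather*}
As $s\to0$, we have
\begin{equation}\label{e_par}
\omega N=o(h\ell),\qquad h/D^2+h/s+\ell^2=o(s),\qquad s=o(\eta),\qquad h=o(s^r).
\end{equation}
If a unit segment of a regular orbit $\zeta$ is a subarc of a closed curve with $\A_0\le Cs^2$, then on that segment
\begin{equation}\label{e_vel}
|\dot\zeta-X(\zeta)|\le Cs^{2/3}\le\ell .
\end{equation}
This follows from (\ref{e_X}), since the left side is Lipschitz in time.

\subsection{Construction of the wells}

\begin{lemma}\label{l_wells}
For small $s$, there are $W\in C^3(M)$ and a loop $\gamma$ with $|\gamma|\le N$ such that:
\begin{enumerate}
\item[(i)] $W\ge0$, $\|W\|_{C^k}\le Chs^{-k}$ for $0\le k\le3$, and $-C\omega\le c(W)\le0$;
\item[(ii)] $\A_W(\gamma)\le s^{4.2}$;
\item[(iii)] if $x\in N^{2s}(\gamma)$, $|v-X(x)|\le\ell$, and $q\in T_xM$ is orthogonal to $v$, then $\Hess W(q,q)\ge\eta|q|^2/3$.
\end{enumerate}
\end{lemma}

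\begin{proof}
Let $\gamma_0$ attain $a_0(T)\le C_0s^3$. Take a maximal $(\ell/2)$-separated subset of $\{|X|\ge v_0/2\}$. At each of its points $z$, choose normal coordinates $(\tau,y)\in\R\times\R^{n-1}$ with $X(z)$ along the positive $\tau$-axis. The boxes $B_z:=\{|\tau|\le3\ell,\ |y|\le4\ell\}$ have bounded overlap.

Near $B_z$, a regular orbit satisfying (\ref{e_vel}) has $\dot\tau\ge c$ and $|\dot y|\le C\ell$. So each visit to $B_z$ is part of a \emph{pass} from $\tau=-3\ell$ to $\tau=3\ell$, during which $y$ varies by $O(\ell^2)=o(s)$. By (R1), distinct passes are separated by time at least $1$. Choose one value of $y$ from each pass of $\gamma_0$. This gives a set $Y$ of at most $T$ points. By counting, there are $R\in[\ell,2\ell]$ and $o_1,\dots,o_{n-1}\in\R$ such that
\begin{equation}\label{e_avoid}
\bigl||y|-R\bigr|\ge4D\quad\text{and}\quad\langle y_k-o_k\rangle\ge10s\qquad\text{for all $y\in Y$ and all $k$},
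\end{equation}
where $\langle x\rangle$ is the distance from $x$ to $P\Z$.

Let $g$ be a $P$-periodic $C^3$ function with
\[
g(x)=\tfrac12\eta(x-P/2)^2+h\max\{0,\,6-\langle x\rangle/s\}^4\qquad\text{for }x\in[s,P-s].
\]
We extend it over $[-s,s]$ so that $g\ge h$ there and $|g^{(k)}|\le Chs^{-k}$ everywhere for $k\le3$. Then $g\ge h$ where $\langle x\rangle\le5s$, $g''\ge\eta$ where $\langle x\rangle\ge s$, and $g\le C\omega$ where $\langle x\rangle\ge6s$.

Choose radial functions $\chi,b\colon\R^{n-1}\to[0,1]$ whose $k$-th derivatives are $O(D^{-k})$, as follows. We require $\chi=1$ for $|y|\le R-D$ and $\chi=0$ for $|y|\ge R+D$. We require $b=1$ for $||y|-R|\le2D$ and $b=0$ for $||y|-R|\ge3D$. Let $\beta\colon\R\to[0,1]$ be a fixed smooth function supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. Define
\[
F(y):=\chi(y)\sum_kg(y_k-o_k)+hb(y),\qquad W_z:=\beta(\tau/\ell)F(y),\qquad W:=\sum_zW_z .
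\]
The derivative bounds in (i) hold since $D,\ell\ge s$. By (\ref{e_avoid}), $W\le C\omega$ on $\gamma_0$. This gives the bound on $c(W)$.

By (\ref{e_par}), $\|W\|_r\to0$, so Proposition~\ref{p_poly} applies to $W$. Let $\gamma$ attain $a_W(N)\le C_0s^{4.4}$. Then (ii) holds, $\gamma$ is regular, and
\begin{equation}\label{e_pay}
\A_0(\gamma)+\int_\gamma W=\A_W(\gamma)-c(W)|\gamma|\le C\omega N=o(h\ell).
\end{equation}
In particular, $\gamma$ satisfies (\ref{e_vel}).

\smallskip
\emph{Claim.} Every point of $\gamma$ in $B_z$ has $||y|-R|>3D/2$. If it also has $|y|<R$, then $\langle y_k-o_k\rangle>4s$ for all $k$.

\smallskip
Otherwise $F\ge h$ during the whole pass through that point. Then $\int_\gamma W\ge ch\ell$, contrary to (\ref{e_pay}). This proves the claim.

Now let $x,v,q$ be as in (iii), with $|q|=1$ and $x$ in the support of $W_z$. By the claim, either $|y|>R+D$ at $x$, or $|y|<R-D$ and $\langle y_k-o_k\rangle>s$ for all $k$. So the Hessian of $F$ is at least $-Ch/D^2$ in the first case, and at least $\eta-Ch/D^2$ in the second. The $\tau$-component of $q$ is $O(\ell)$. Hence the terms containing derivatives of $\beta$, like those containing Christoffel symbols, are $O(h/s)$. Thus
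\[
\Hess W_z(q,q)=\beta(\tau/\ell)\,\nabla^2F(q_y,q_y)+O(h/s).
\]
This is at least $-s$ for every $z$. It is at least $\eta/2$ for a point $z$ within $\ell/2$ of $x$, and such a point exists. Summing over $z$ proves (iii).
\end{proof}

\subsection{Coercivity}
Let $\zeta$ be a regular orbit. Choose isometries $E(t)\colon\R^{n-1}\to\dot\zeta(t)^\perp$ that are parallel in the normal bundle, and set $\Phi(t,y):=\exp_{\zeta(t)}(E(t)y)$. For small $(y,p,\theta)\in\R^{n-1}\times\R^{n-1}\times\R$, define
\[
\Lambda_V(t,y,p,\theta):=e^\theta\Bigl(L\bigl(\Phi,e^{-\theta}(\partial_t\Phi+\partial_y\Phi\,p)\bigr)+V(\Phi)+c(V)\Bigr).
\]
For $Z=(y,\dot y,\theta)$, the integral $\int\Lambda_V(t,Z)\,dt$ is the action $\A_V$ of the curve $\Phi(t,y(t))$ traversed with time element $e^{\theta(t)}dt$. The function $\Lambda_0$ has uniformly bounded derivatives in $(y,p,\theta)$ up to order $4$. Let $M_V(t)$ be the Hessian of $\Lambda_V(t,\cdot)$ at $0$, and put
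\[
Q_V(Z):=\int M_V(t)(Z,Z)\,dt .
\]
Here $y\in H^1$ and $\theta\in L^2$ have compact support, and $\|\cdot\|_2$ will denote the $L^2$ norm.

For a cutoff function $\chi(t)$, write $Z_\chi:=(\chi y,(\chi y)^{\cdot},\chi\theta)$ and $\widehat y:=(0,y,0)$. Every symmetric bilinear form $K$ satisfies
\begin{equation}\label{e_ims}
K(Z_\chi,Z_\chi)=K(Z,Z_{\chi^2})+\dot\chi^2K(\widehat y,\widehat y).
\end{equation}

\begin{lemma}\label{l_coercive}
Let $W,\gamma$ be as in Lemma~\ref{l_wells}. Let $V=W+V'$ with $\|V'\|_\infty\le Cs^3$ and $\|V'\|_{C^2}\le Cs$. If $s$ is small, then $Q_V(Z)\ge s\|Z\|_2^2$ along every Mather orbit $\zeta$ of $V$ contained in $N^{2s}(\gamma)$.
\end{lemma}

\begin{proof}
\emph{Step 1: $\zeta$ almost minimizes $\A_0$.} We have $|c(V)|\le C\omega$ and $\A_V(\gamma)\le s^2$. Let $I$ be an interval with $1\le|I|\le4s^{-1/2}$. By Lemma~\ref{l_splice}, $\zeta|_I$ is a subarc of a loop $\Gamma$ with $\A_V(\Gamma)\le Cs^2$ and $|\Gamma|\le Cs^{-1/2}$. Since $W\ge0$,
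\begin{equation}\label{e_window}
\A_0(\Gamma)\le\A_V(\Gamma)+C\omega|\Gamma|\le Cs^2 .
\end{equation}
In particular, $\zeta$ satisfies (\ref{e_vel}). Lemma~\ref{l_wells} now gives
\begin{equation}\label{e_diff}
\begin{split}
Q_V(Z)-Q_0(Z)&=\int\Bigl(\Hess V(Ey,Ey)+2\theta\,dV(Ey)+\theta^2(V+c(V))\Bigr)dt\\
&\ge\frac\eta3\|y\|_2^2-Cs\|Z\|_2^2 .
\end{split}
\end{equation}

The restriction of $M_0$ to the variables $(p,\theta)$ is
\[
\partial_v^2L(Ep-\theta\dot\zeta,\,Ep-\theta\dot\zeta)-\theta^2\,(\partial_vL\cdot\dot\zeta-L).
\]
The last factor equals $V+c(V)=O(h)$. Since $Ep\perp\dot\zeta$, this restriction is uniformly positive definite. Hence
\begin{equation}\label{e_garding}
Q_0(Z)\ge c\|Z\|_2^2-C\|y\|_2^2 .
\end{equation}

\smallskip
\emph{Step 2: we show that}
\begin{equation}\label{e_almost}
Q_0(Z)\ge-Cs\|y\|_2^2 .
\end{equation}
First minimize $Q_0(Z)/\|y\|_2^2$ over $y\in H_0^1(I)$ and $\theta\in L^2(I)$. By (\ref{e_garding}), a minimizer $Z$ exists. Suppose that the minimum is $-\nu<0$. Then $\nu\le C$ and $\|Z\|_2\le C\|y\|_2$. The momentum $\pi:=(M_0Z)_p$ satisfies $\dot\pi=(M_0Z)_y+\nu y$, and $(M_0Z)_\theta=0$. By the positivity above, $|Z|$ is comparable to $|(y,\pi)|$, and $(y,\pi)$ solves a linear equation with bounded coefficients. If we normalize $\sup|Z|=1$, it follows that
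\[
\|y\|_2\ge c\qquad\text{and}\qquad\int|Z|^4\le C\|y\|_2^2 .
\]

For small $a>0$, replace $\zeta|_I$ in $\Gamma$ by the curves corresponding to $aZ$ and to $-aZ$. Both resulting closed curves have $\A_0\ge0$. Add these two inequalities and use (\ref{e_window}). The odd terms of the Taylor expansion cancel, so
\[
(\nu a^2-Ca^4)\|y\|_2^2\le Cs^2 .
\]
Taking $a^2$ to be a small constant multiple of $\nu$ gives $\nu\le Cs$. This proves (\ref{e_almost}) for variations supported in $I$.

In general, choose $\chi_i$ with $\sum\chi_i^2=1$, supported in intervals of length $4s^{-1/2}$, such that $\sum\dot\chi_i^2\le Cs$. By (\ref{e_ims}), $\sum_iQ_0(Z_{\chi_i})\le Q_0(Z)+Cs\|y\|_2^2$. This gives (\ref{e_almost}).

\smallskip
\emph{Step 3.} Take the convex combination of (\ref{e_garding}) and (\ref{e_almost}) with weights $C's$ and $1-C's$, where $C'$ is a large constant, and add (\ref{e_diff}). The result is $Q_V(Z)\ge s\|Z\|_2^2+(\eta/3-C''s)\|y\|_2^2$. Since $s=o(\eta)$, the lemma follows.
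\end{proof}

\subsection{Proof of Proposition~\ref{p_exp}}
Fix a small $s$. Apply Lemma~\ref{l_conf} to $W$ and $\gamma$, and take an ergodic component $\mu$ of the resulting measure. Let $\varphi$ be as in Proposition~\ref{p_facts}~(iv), with $\|\varphi\|_{C^3}\le s^3$, and set $V_*:=W+V'+\varphi$. Then $\|V_*\|_r<\epsilon/4$, and the Ma\~n\'e set of $L+V_*$ is the support of $\mu$.

Let $\epsilon_*\le s^3$ be small. By Lemma~\ref{l_loc}, the orbits $\zeta$ and $\xi$ lie in $N^{2s}(\gamma)$, and their velocities are as close to $X_{V_*}$ as we wish. So Lemma~\ref{l_coercive} applies along $\zeta$. Replace $\sigma(t)$ by the phase of $\xi(t)$, which changes it by $O(\epsilon_*)$, and shift time on $\zeta$ so that $\sigma(0)=0$. By (R3), part of $\xi$ is represented over $J:=[-m/2,m/2]$ by some $Z=(y,\dot y,\theta)$. Moreover, $\sup|Z|\to0$ uniformly as $\epsilon_*\to0$.

Both orbits have energy $c(V)$, so both $Z$ and $0$ are critical for $\int\Lambda_V$. Let $K(t)$ be the average of the Hessian of $\Lambda_V(t,\cdot)$ over the segment from $0$ to $Z(t)$. Then $\int K(Z,Z_{\chi^2})\,dt=0$ for every Lipschitz $\chi$ vanishing at the ends of $J$. For small $\epsilon_*$ we have $|K-M_V|\le s/2$, by the uniform continuity of the second derivatives of $V_*$. By Lemma~\ref{l_coercive} and (\ref{e_ims}),
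\[
\frac s2\int_J\chi^2|y|^2\le\int_JK(Z_\chi,Z_\chi)\le C\int_J\dot\chi^2|y|^2 .
\]
Take $\chi(t):=e^{4\lambda(m/2-|t|)}-1$, so that $|\dot\chi|=4\lambda(\chi+1)$. If $\lambda^2$ is a small multiple of $s$, we get $\int_J\chi^2|y|^2\le Cm$. Hence $|y|\le C_*e^{-\lambda m}$ somewhere in $[-1/2,1/2]$. This proves the proposition. \qed

\section{Loops whose action is small compared with their gap}\label{s_count}

In this section, we improve the polynomial bound of Proposition~\ref{p_poly} to a stretched exponential one along a sequence of periods. We need only the following consequence.

\begin{prop}\label{p_power}
There is $V\in C^3(M)$ with $\|V\|_r<\epsilon/2$ and $\|V-V_*\|_{C^2}<\epsilon_*/2$ such that $a_V(2T)\le a_V(T)^{9/8}$ for arbitrarily large $T$.
\end{prop}

\subsection{Choice of the potential}
For each $j\ge1$, fix a finite smooth partition of unity $\{\varphi_{j,i}\}_i$ on $M$. We require that the supports have diameter at most $2^{-j}$, that each ball of radius $2^{-j}$ meet at most $C$ of them, and that $\|\varphi_{j,i}\|_{C^3}\le C2^{3j}$. For finite signed measures on $TM$, put
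\[
(\nu,\nu'):=\sum_{j,i}2^{-4j}\nu(\varphi_{j,i})\,\nu'(\varphi_{j,i}).
\]
This form is weakly continuous on probability measures. Fix a small $\iota>0$, and let $\mu$ minimize $\mathcal F(\nu):=\int(L+V_*)\,d\nu-\iota(\nu,\nu)$ over closed measures. Set
\[
V:=V_*-2\iota\sum_{j,i}2^{-4j}\mu(\varphi_{j,i})\,\varphi_{j,i}.
\]
Then $\|V-V_*\|_{C^3}\le C\iota$, so $V$ satisfies the two norm bounds of Proposition~\ref{p_power}. For every closed measure $\nu$,
\[
\int(L+V)\,d(\nu-\mu)=\mathcal F(\nu)-\mathcal F(\mu)+\iota(\nu-\mu,\nu-\mu)\ge\iota(\nu-\mu,\nu-\mu).
\]
So $\mu$ is minimizing for $L+V$. From now on, constants may depend on $V$ and $\iota$. Let $\varphi$ be a sum of $p$ distinct functions of the $j$-th partition. Taking $\nu=\mu_\Gamma$ and using the Cauchy--Schwarz inequality, we get, for every loop $\Gamma$,
\begin{equation}\label{e_equi}
\Bigl|\int_\Gamma\varphi-|\Gamma|\,\mu(\varphi)\Bigr|\le C\,2^{2j}\bigl(p\,|\Gamma|\,\A_V(\Gamma)\bigr)^{1/2}.
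\end{equation}

\subsection{Counting orbit segments}
For $A\in(0,1)$, let $G(A)$ be the least period of a loop with $\A_V\le A$; it exists by Tonelli's theorem. By Proposition~\ref{p_poly}, $G(A)\le CA^{-1/40}$. Since $V\notin\sP$, we have $G(A)\to\infty$ as $A\to0$.

\begin{lemma}\label{l_count}
For all sufficiently small $\rho=2^{-j}$, we have $G\bigl(e^{-cG(\rho)}\bigr)\le C\,G(\rho^{30})^3$.
\end{lemma}

\begin{proof}
Set $\delta:=\rho^5$, $T:=G(\delta^6)\le C\rho^{-3/4}$, and $m:=G(\rho)/2\le T$. Let $\gamma$ attain $a_V(T)\le\delta^6$.

\smallskip
\emph{Step 1: two segments with nearly the same endpoints.} Let $\varphi$ be the sum of the functions at scale $\delta$ whose supports meet $\gamma$. There are at most $C|\gamma|/\delta$ of them, and $\varphi=1$ on $\gamma$. So (\ref{e_equi}) gives $\mu(\varphi)\ge1-C\delta^{1/2}$. Put $J:=10(T+2)^2$. Since $J\delta^{1/2}\le C\rho$ and $\mu$ is invariant, there is a Mather orbit $\zeta$ with $\zeta(im)\in N^\delta(\gamma)$ for all integers $0\le i\le J$.

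By (\ref{e_X}), we can follow $\zeta$ and $\gamma$ together for a time at most $1$. This gives times $t_i\in[im,im+1]$ and integers $k_i\in[0,T+1]$ with $d(\zeta(t_i),\gamma(k_i))\le C\delta$. Two of the pairs $(k_{2i},k_{2i+1})$ coincide. Denote the corresponding intervals $[t_{2i},t_{2i+1}]$ by $[a,b]$ and $[a',b']$, with $b<a'$. Then
\[
d(\zeta(a),\zeta(a'))\le C\delta,\qquad d(\zeta(b),\zeta(b'))\le C\delta,\qquad b'-a\le CT^3 .
\]

\smallskip
\emph{Step 2: $\zeta([a',b'])\subseteq N^{2\rho}(\zeta([a,b]))$.} Let $x\in\zeta([a',b'])$. Now let $\varphi$ be the sum of the functions at scale $\rho$ whose supports meet $N^\rho(x)$. There are at most $C$ of them. We have $\varphi=1$ on $N^\rho(x)$ and $\varphi=0$ outside $N^{2\rho}(x)$. By (R1) and Lemma~\ref{l_split}, two visits of a Mather orbit to $N^{2\rho}(x)$ are separated by a time at most $C\rho$ or at least $G(C\rho^2)$. Hence $\mu(\varphi)=o(\rho)$.

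By Lemma~\ref{l_split}, the segments $\zeta|_{[a,a']}$ and $\zeta|_{[b,b']}$ close up to loops with $\A_V\le C\delta^2$. Closing them changes the integrals of $\varphi$ by $O(\delta/\rho)$. For each of these loops, the right side of (\ref{e_equi}) is at most $C\rho^{-2}T^{3/2}\delta\le C\rho^{15/8}$. Their periods differ by at most $2$. Subtracting the two estimates gives
\[
\int_{a'}^{b'}\varphi(\zeta)\,dt-\int_a^b\varphi(\zeta)\,dt=o(\rho).
\]
The first integral is at least $c\rho$. So the second is positive, and $\zeta([a,b])$ meets $N^{2\rho}(x)$.

\smallskip
\emph{Step 3: closing.} The interval $[a-1,b+1]$ is shorter than $G(\rho)$. By Lemma~\ref{l_split}, points of $\zeta|_{[a-1,b+1]}$ whose times differ by at least $2$ are at distance at least $c\sqrt\rho$. So for $t\in[a',b']$, the nearest point to $\zeta(t)$ on this arc is unique, and its parameter depends continuously on $t$. Proposition~\ref{p_exp}, applied around the midpoint of $[a',b']$, gives times $t,t'$ with $2\le t-t'\le CT^3$ and $d(\zeta(t),\zeta(t'))\le Ce^{-\lambda m/3}$. Lemma~\ref{l_split} now gives a loop of period at most $CT^3$ with $\A_V\le e^{-cG(\rho)}$.
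\end{proof}

\begin{proof}[Proof of Proposition~\ref{p_power}]
Put $f(u):=G(e^{-u})$. By Lemma~\ref{l_count} and monotonicity, $f(cf(u))\le Cf(31u)^3$ for large $u$. Suppose that $f(u)\ge u^4$ for all large $u$. Then $f(v^{3.5})\le f(v)^{3.2}$ for all large $v$. Iterating, we get
\[
4\cdot3.5^k\log v\le\log f\bigl(v^{3.5^k}\bigr)\le3.2^k\log f(v)\qquad\text{for all }k,
\]
which is impossible. Hence $a_V(T)\le\exp(-T^{1/4})$ for arbitrarily large $T$.

If $a_V(2T)>a_V(T)^{9/8}$ held for all large $T$, then $-\log a_V(T)=O(T^{\log_2(9/8)})$. This is a contradiction, since $\log_2(9/8)<1/4$.
\end{proof}

\section{Proofs of the main theorems}\label{s_proofs}

We first reduce to the Assumptions. Suppose that a smooth potential $V_0$ is not a $C^r$ limit of smooth potentials in $\sH(L)$. By Proposition~\ref{p_facts}~(v), some $C^r$ ball about $V_0$ is disjoint from $\sP$. Choose a small $\varphi$ as in Proposition~\ref{p_facts}~(iv). Then the Lagrangian $L+V_0+\varphi+c(V_0)$ satisfies the Assumptions.

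\begin{proof}[Proof of Theorem~\ref{t_slow}]
If the conclusion fails, apply this reduction with $V_0=0$. Since $\varphi\ge0$ and $c(\varphi)=c(0)$, Proposition~\ref{p_poly} gives $a(T)\le a_\varphi(T)\le C_0T^{-2/(r-2)}$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_main}]
Openness follows from Proposition~\ref{p_facts}~(v). For density, it suffices to show that the Assumptions with $r=2+\frac1{20}$ lead to a contradiction.

Take $V$ and a large $T$ as in Proposition~\ref{p_power}. Let $B:=a_V(T)$, and let $\gamma$ attain $A:=a_V(2T)\le B^{9/8}$. By Lemma~\ref{l_split}, $\gap(\gamma)\ge10\Delta$ with $\Delta:=c\sqrt B$. Set $\eta:=\Delta^{1/10}$ and $e:=A/|\gamma|>0$. As $T\to\infty$, we have $\Delta\to0$ and
\begin{equation}\label{e_final}
A/\eta\le C\Delta^{2.15}=o(\eta\Delta^2).
\end{equation}
Let $W$ be the $(\eta,\Delta)$-channel of $\gamma$. By (\ref{e_channel}), $\|W\|_r\le C\Delta^{1/20}$. So for large $T$ we have $V+W\notin\sP$, and Proposition~\ref{p_exp} applies to $V+W$.

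Comparison with $\gamma$ gives $0\le c(V)-c(V+W)\le e$. Hence $\int W\,d\nu\le e$ for each minimizing measure $\nu$ of $L+V+W$. By recurrence, there is a Mather orbit $\zeta$ of $V+W$ with $W(\zeta(t))\le2e$ at arbitrarily large positive and negative times. At such times, $d(\zeta(t),\gamma)^2\le2e/\eta$.

\smallskip
\emph{Claim.} The orbit $\zeta$ is contained in $N^\Delta(\gamma)$.

\smallskip
Fix $t\in\R$. Let $t_1\le t-3$ be the last, and $t_2\ge t+3$ the first, time with $W(\zeta)\le2e$. Lemma~\ref{l_splice}, applied to $V+W$, gives a loop $\Gamma$ containing $\zeta|_{[t_1+1,t_2-1]}$ with
\[
\A_V(\Gamma)+\int_\Gamma W\le\A_{V+W}(\Gamma)+e|\Gamma|\le CA/\eta+e(t_2-t_1).
\]
By the choice of $t_1$ and $t_2$, we have $\int_\Gamma W\ge2e(t_2-t_1-8)$. Together with (\ref{e_final}), this gives
\[
\A_V(\Gamma)+\frac12\int_\Gamma W\le CA/\eta=o(\eta\Delta^2).
\]
By (\ref{e_channel}), $d(\zeta,\gamma)=o(\Delta)$ at some time in $[t-1,t]$. By (\ref{e_X}), both $\zeta|_{[t-1,t]}$ and $\gamma$ follow the flow of $X_V$ for a unit time up to an error $o(\Delta)$. So $d(\zeta(t),\gamma)=o(\Delta)$, uniformly in $t$. The claim follows.

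\smallskip
By the claim and (R3), the phase of $\zeta$ relative to $\gamma$ lifts to a homeomorphism $p\colon\R\to\R$ with derivative in $[1/2,2]$. Put $\sigma(t):=p^{-1}(p(t)+|\gamma|)$. Then
\[
d(\zeta(t),\zeta(\sigma(t)))\le2\Delta\qquad\text{and}\qquad|\gamma|/2\le\sigma(t)-t\le2|\gamma|
\]
for all $t$. Apply Proposition~\ref{p_exp} with $\xi=\zeta$, and then Lemma~\ref{l_split}. We get $a_{V+W}(2|\gamma|+1)\le C\exp(-2\lambda m)$ for every large $m$. Thus $a_{V+W}(2|\gamma|+1)=0$, so $V+W\in\sP$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_coh}]
Choose smooth closed forms $\varpi_1,\varpi_2,\dots$ whose classes are dense in $H^1(M,\R)$. By Theorem~\ref{t_main}, the set $c^r(M)\cap\bigcap_i\sH(L-\varpi_i)$ is residual in $c^r(M)$. For $V$ in this set, the classes with $V\in\sH(L-\varpi)$ are dense. They form an open set by Proposition~\ref{p_facts}~(v).
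\end{proof}

\end{document}
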